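\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.08in]{geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem*{theoremD}{Theorem D}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Qbar}{\overline{\mathbf Q}}
\newcommand{\Qp}{\mathbf{Q}_p}
\newcommand{\Qpbar}{\overline{\mathbf Q}_p}
\newcommand{\Zp}{\mathbf{Z}_p}
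\newcommand{\Cp}{\mathbf{C}_p}
\newcommand{\Fbarp}{\overline{\mathbf{F}}_p}
\newcommand{\Ga}{\mathbf{G}_a}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\tube}[1]{\mathopen{]}#1\mathclose{[}}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Algebraic independence on the ordinary locus]
{Algebraic independence for Katz's $p$-adic Eisenstein series $E_2$:\\
Crystalline periods over fields of transcendence degree one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{Primary 11J85, 11J91; Secondary 11F33, 11G10, 14F30.}
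\keywords{$p$-adic modular forms, algebraic independence, crystalline
periods, Serre--Tate parameter, canonical lift}

\begin{abstract}
Let $E$ be an elliptic curve over $\Cp$ with good ordinary reduction and
without complex multiplication. We prove that the values of $E_2$, $E_4$,
$E_6$ at $E$ and the logarithm of its Serre--Tate parameter, normalized by
the period of the canonical lift, generate a field of transcendence degree
at least two over $\Q$. This is an analogue of Chudnovsky's theorem on the
ordinary locus. The curve need not be defined over a number field, so the
result applies at every nonelliptic zero of Katz's $E_2$. It follows from
a theorem on abelian varieties with good reduction. If the de Rham classes
vanishing on an abelian subvariety of the reduction are defined over a
field of transcendence degree one, and the subvariety has no liftable
part, then its dimension is at most half of the total. The constant one
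half is optimal. The transcendence degree expected for $E$ is at least
three, and this remains open.
\end{abstract}
\maketitle

\section{Introduction}

Let $E_2$, $E_4$, $E_6$ be the normalized Eisenstein series of level one.
Chudnovsky proved that at least two of their values are algebraically
independent at every point of the complex upper half-plane
\cite{Chudnovsky}. Bertrand obtained the same statement on the punctured
$p$-adic disc at the cusp \cite{Bertrand}, and Nesterenko strengthened
both results \cite{Nesterenko}; see also Andr\'e's approach through
$G$-functions \cite{AndreG}. These proofs use a period lattice, the Tate
uniformization, or an expansion at the cusp. Katz's unit-root splitting
defines $E_2$ at all elliptic curves with good ordinary reduction
\cite{Katz1973}, where none of these tools is available.

In this paper we prove an algebraic independence theorem on this part of
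the modular curve. Its motivation is the work of Sebbar and Besrour
\cite{SB}, who determine the zeros of Katz's $E_2$ and relate their
arithmetic nature to the $p$-adic period conjecture of Ancona and
Fr\u{a}\c{t}il\u{a} \cite{AF}. Since that conjecture predicts that the
nonelliptic zeros are transcendental, we make no algebraicity assumption
on the curve.

Fix inclusions $\Qbar\subset\Qpbar\subset\Cp$, with $|p|=1/p$. Algebraic
independence is over $\Q$ unless another field is named. For Theorems A
and B, let $p\geq5$ and let $E/\Cp$ have good ordinary reduction
$\overline E$. The canonical lift $E^{\can}$ of $\overline E$ has complex
multiplication (CM). Choose an invariant differential $\omega_0\neq0$ on
it, defined over $\Qbar$. A generator of the $p$-adic Tate module of
$\overline E$ determines the Serre--Tate parameter $q$ of $E$. It also
determines differentials $\omega_{\can}$ on $E$ and $\omega_{0,\can}$ on
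$E^{\can}$, pulled back from $dT/T$ on the formal multiplicative group.
Define $\Omega$, $\omega$ and $t$ by
\begin{equation}\label{eq:normalization}
 \omega_{0,\can}=\Omega\,\omega_0,\qquad
 \omega=\Omega^{-1}\omega_{\can},\qquad
 t=\Omega^{-2}\log q,
\end{equation}
and put
\[
 P=E_2(E,\omega),\qquad Q=E_4(E,\omega),\qquad R=E_6(E,\omega).
\]
The numbers $t,P,Q,R$ do not depend on the generator.

\begin{theoremA}
If $E$ does not have CM, then at least two of the numbers $t,P,Q,R$ are
algebraically independent.
\end{theoremA}

Suppose that $E$ and a differential $\omega_E$ are defined over $\Qbar$.
The theorem then says that two of the three numbers
\begin{equation}\label{eq:three}
 E_2(E,\omega_E),\qquad t,\qquad \omega/\omega_E
\end{equation}
are algebraically independent. These generate the $p$-adic periods of
$E\times E^{\can}$, and \cite[Conjecture~8.3]{AF} predicts the
independence of all three. We fall short of this prediction by one.

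For curves over $\Qpbar$, the numbers $q$ and $\Omega$ contribute two
further transcendentals. This is a local Galois phenomenon, of the kind
studied for Fontaine's periods by Mohajer \cite{Mohajer}. Combining it
with Theorem A gives the following result, in which $E_k$ stands for
$E_k(E,\omega_{\can})$.

\begin{theoremB}
If $E$ is a zero of Katz's $E_2$ with $j(E)\neq0,1728$, then at least
four of the five numbers
\[
 q,\quad\log q,\quad\Omega,\quad E_4,\quad E_6
\]
are algebraically independent. If $E$ is defined over $\Qbar$ and does
not have CM, then the same holds for $q$, $\log q$, $\Omega$, $E_2$,
$E_4$.
\end{theoremB}

Our main result concerns abelian varieties of any dimension, at any
prime $p$ and with any Newton polygon. Let $A/\Qpbar$ be an abelian
variety with good reduction $\overline A/\Fbarp$. Its de Rham cohomology
is the crystalline cohomology of $\overline A$. An abelian subvariety
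$B\subset\overline A$ therefore defines the subspace
\[
 V_B\subset H^1_{\dR}(A/\Qpbar)
\]
of classes which vanish on $B$. We say that $B$ has \emph{no liftable
part} if it contains the reduction of no nonzero abelian subvariety
of $A$.

\begin{theoremC}
Let $\Lambda\subset\Qpbar$ be an algebraically closed field of
transcendence degree at most one over $\Q$. Let $A/\Lambda$ be an abelian
variety with good reduction, and let $B\subset\overline A$ be an abelian
subvariety with no liftable part. If $V_B$ is spanned by classes in
$H^1_{\dR}(A/\Lambda)$, then
\[
 \dim B\leq\tfrac12\dim A.
\]
\end{theoremC}

Equality can occur, as Remark~\ref{rem:sharp} shows. For abelian
varieties $X,Y$ over $\Lambda$ with good reduction, call
$\varphi\in\Hom(\overline X,\overline Y)\otimes\Q$
\emph{$\Lambda$-rational} if $\varphi^*$ maps $H^1_{\dR}(Y/\Lambda)$ into
$H^1_{\dR}(X/\Lambda)$. For varieties over $\Qbar$, the matrix entries of
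such maps $\varphi^*$ are $p$-adic periods in the sense of Andr\'e
\cite{AndreBook} and of \cite{AF}. We write $\End^0=\End\otimes\Q$.

\begin{theoremD}
Let $\Lambda$ and $A$ be as in Theorem C.
\begin{enumerate}
\item[(i)] If there is a $\Lambda$-rational isogeny from $\overline A$ to
the reduction of a CM abelian variety, then $A$ has CM.
\item[(ii)] If $A$ is simple, the $\Lambda$-rational elements of
$\End^0(\overline A)$ form an algebra of dimension at most
$2\dim_\Q\End^0(A)$.
\end{enumerate}
\end{theoremD}

For example, let $A/\Qbar$ have good reduction and endomorphism ring
$\Z$. By (ii), its $p$-adic periods generate a field of transcendence
degree at least two, except possibly when $A$ is an elliptic curve with
ordinary reduction. Part (i) gives algebraic independence of $p$-adic
values of hypergeometric series at CM base points; see
Corollary~\ref{cor:Legendre}. We have found no published algebraic
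independence result over $\Q$ for such periods at a place of good
reduction.

In the proof of Theorem C, the variety $B$ takes the place of the period
lattice. The classes in $V_B$ have single-valued primitives on the tube
of $B$. Since $B$ is proper, this tube carries few analytic sections, and
the box principle gives an algebraic function which is very small along
an analytic subgroup. Counting sections on formal neighborhoods of a
proper subvariety is a device of Hartshorne \cite{Hartshorne}. It is used
in arithmetic algebraization by Bost \cite{Bost}, and tubes appear in the
related work of Bost and Chambert-Loir \cite{BCL}. The construction of a
small auxiliary function without prescribed zeros follows Waldschmidt
\cite{Waldschmidt}. We conclude with Philippon's zero estimate
\cite{Philippon} and Gelfond's criterion. We do not use the recently
announced results on complex periods which are quoted in
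\cite[\S8]{Ising}.

Section~\ref{sec:extension} attaches a vector extension to a hypothetical
counterexample to Theorem C. Section~\ref{sec:tube} contains the analytic
estimate and Section~\ref{sec:zero} the zero estimate. Theorems C and D
are proved in Section~\ref{sec:degreeone}. Section~\ref{sec:ordinary}
treats the ordinary locus, the Legendre family, and the question left
open.

\section{Crystalline classes and vector extensions}\label{sec:extension}

\subsection{Classes vanishing on a subvariety}

We use the following properties of rigid cohomology
\cite[\S1]{Berthelot}, \cite{LeStum}. Let $K/\Qp$ be finite, with residue
field $k$, and let $\cA$ be an abelian scheme over $\cO_K$ with generic
fiber $A$. The tube $\tube Z$ of a closed subvariety $Z\subset\cA_k$ is
the open subspace of $A^{\mathrm{an}}$ formed by the points reducing
into $Z$. Since $Z$ is proper,
\begin{equation}\label{eq:rigid}
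 H^1_{\mathrm{rig}}(Z/K)=H^1_{\dR}(\tube Z).
\end{equation}
In particular $H^1_{\mathrm{rig}}(\cA_k/K)=H^1_{\dR}(A/K)$, and pullback
along $Z\subset\cA_k$ is restriction to the tube. Rigid cohomology is
functorial for all $k$-morphisms, and on smooth proper varieties it is
crystalline cohomology tensored with $K$.

Extending scalars to $\Qpbar$ gives an additive contravariant functor $H$
on abelian varieties over $\Fbarp$, with $\dim H(Z)=2\dim Z$. By
Poincar\'e reducibility it is exact on the isogeny category. Hence
\[
 V_B=H(\overline A/B),\qquad \dim V_B=2(\dim A-\dim B).
\]

\begin{lemma}\label{lem:restriction}
Let $A'\subset A$ be an abelian subvariety, and let $B'$ be the reduced
identity component of the inverse image of $B$ in $\overline{A'}$. Then
restriction to $A'$ maps $V_B$ onto $V_{B'}$.
\end{lemma}

\begin{proof}
The map $\overline{A'}/B'\to\overline A/B$ has finite kernel. It
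therefore induces a surjection on $H$.
\end{proof}

From now until the end of \S\ref{subsec:proofC}, we assume that Theorem C
is false and fix a counterexample with $\dim A$ minimal. Enlarging
$\Lambda$, we may suppose that it contains a transcendental number
$\theta$ with $|\theta|\leq1$. Put
\[
 d=\dim A,\qquad l=\dim B,\qquad c=d-l,\qquad
 V=V_B\cap H^1_{\dR}(A/\Lambda).
\]
Then $2l>d$ and $\dim_\Lambda V=2c$. Also $c\geq1$, because $B$ has no
liftable part.

Every abelian subvariety $A'$ of $A$ over an extension of $\Lambda$ is
defined over $\Lambda$. By Lemma~\ref{lem:restriction}, the pair
$(A',B')$ satisfies the hypotheses of Theorem C. Minimality gives
\begin{equation}\label{eq:minimal}
 2\dim B'\leq\dim A'\qquad\text{whenever }A'\neq A.
\end{equation}
All implied constants below, and the positive integers $C_1,C_2,\ldots$,
depend only on this counterexample and on the fixed choices attached
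to it.

\subsection{The vector extension}

Choose an effective divisor $\Theta$ on $A/\Lambda$, not containing the
origin, such that $L=\cO(\Theta)$ is symmetric and very ample. The
coordinate ring of $A\setminus\Theta$ is generated by functions
$x_1,\ldots,x_m\in H^0(A,L)$, and we may assume that $x_1,\ldots,x_d$ are
algebraically independent over $\Lambda$. Take a finite affine covering
$(U_i)$ of $A$ and equations $g_i$ for $\Theta$ on $U_i$, with
$U_0=A\setminus\Theta$ and $g_0=1$.

For an invariant derivation $\delta$, write $\delta\log g=\delta g/g$.
The map
\[
 \Lie A\longrightarrow H^1(A,\cO),\qquad
 \delta\longmapsto\bigl(\delta\log(g_i/g_{i'})\bigr)_{i,i'},
\]
is, up to sign, the differential of the isogeny $A\to A^\vee$ defined by
$L$ \cite[\S13]{Mumford}. It is therefore bijective. Consequently every
class in $H^1_{\dR}(A/\Lambda)$ has a \v{C}ech representative given by a
derivation $\delta$ and closed regular forms $\omega_i$ on $U_i$ such
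that $\omega_i+d(\delta\log g_i)$ is independent of $i$. The class is
holomorphic exactly when $\delta=0$.

Choose a basis $\alpha_1,\ldots,\alpha_{2c}$ of $V$, with representatives
$(\delta_j,\omega_{j,i})$, such that $\delta_1,\ldots,\delta_v$ are
linearly independent and $\delta_j=0$ for $j>v$. Thus
\begin{equation}\label{eq:v}
 0\leq v\leq2c.
\end{equation}
Glue the varieties $U_i\times\mathbf A^v$, with fiber coordinates
\[
 u_{j,i}=u_j+\delta_j\log g_i\qquad(1\leq j\leq v),
\]
to obtain a $\Ga^v$-torsor $\pi:G\to A$. It is a commutative algebraic
group over $\Lambda$, an extension of $A$ by $\Ga^v$, whose origin is the
point $u=0$ above $0$ \cite[Ch.~VII, Theorem~7]{Serre}.

Put $u_{j,i}=0$ for $j>v$. For each $j\leq2c$, the forms
$du_{j,i}+\omega_{j,i}$ glue to a regular form on $G$ with de Rham class
$\pi^*\alpha_j$. This form is invariant. Indeed, subtracting an invariant
form with the same restriction to $\Ga^v$ leaves the pullback of a
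regular form on $A$. These forms and the regular forms on $A$ span the
invariant forms on $G$, which are thus identified with
\begin{equation}\label{eq:invariant}
 V+H^0(A,\Omega^1)\subset H^1_{\dR}(A/\Lambda).
\end{equation}
Let $W\subset\Lie G$ be the annihilator of $V$. Choose $\Lambda$-linear
coordinates
\[
 (\xi,\lambda)=(\xi_1,\ldots,\xi_{d+v-2c},\lambda_1,\ldots,\lambda_{2c})
\]
on $\Lie G$ such that $\lambda_j$ corresponds to $\alpha_j$. Then $W$ is
defined by $\lambda=0$. Through the exponential map, a function regular
at the origin of $G$ has a Taylor series in $(\xi,\lambda)$. We write
$F|_W$ for the series obtained from that of $F$ by putting $\lambda=0$.

\subsection{Functions with small polar divisor}

Let $\cE$ be the sheaf on $A$ of functions on $G$ which are affine-linear
on the fibers. It is an extension of $\cO^v$ by $\cO$. For positive
integers $M$ and $D$, put
\[
 \cF_{M,D}=\Sym^D\cE\otimes L^M.
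\]
Its sections are the functions on $G$ of degree at most $D$ on the fibers
whose polar divisor is at most $M\pi^*\Theta$. We shall need $D$ much
larger than $M$. Monomials in the $u_j$ then have poles of too high an
order, and we use differential operators instead.

Lift each $\delta_j$, $j\leq v$, to an invariant derivation
$\widetilde\delta_j$ of $G/\Lambda$. Define
\[
 \nabla_j=\widetilde\delta_j-Mu_j,\qquad
 F_{\mu,\nu}=\nabla_1^{\nu_1}\cdots\nabla_v^{\nu_v}
 \bigl(x_1^{\mu_1}\cdots x_d^{\mu_d}\bigr),
\]
for $\mu\in\N^d$ and $\nu\in\N^v$ with $|\mu|\leq M$ and $|\nu|\leq D$.

\begin{lemma}\label{lem:functions}
The $F_{\mu,\nu}$ are $\Lambda$-linearly independent sections of
$\cF_{M,D}$.
\end{lemma}

\begin{proof}
If $h$ is regular on $\pi^{-1}(U_i)$, then
\[
 \nabla_j(g_i^{-M}h)
 =g_i^{-M}\bigl(\widetilde\delta_jh-Mu_{j,i}h\bigr).
\]
So $\nabla_j$ preserves the bound on the polar divisor. An invariant
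derivation commutes with the translations by $\Ga^v$, and hence sends
each $x_a$ and each $u_j$ into $\Lambda[x]$. It does not increase the
degree in $u$. The part of highest degree in $u$ of $F_{\mu,\nu}$ is
therefore $(-M)^{|\nu|}u^\nu x^\mu$, and these monomials are linearly
independent.
\end{proof}

For each of the derivations $\widetilde\delta_j$ and
$\partial/\partial\xi_i$, write the images of the $x_a$ and $u_j$ as
polynomials in $x$. Let $\gamma=(\gamma_1,\ldots,\gamma_e)$ be a finite
list of elements of $\Lambda$ containing their coefficients, the values
$x_a(0)$, and $\theta$. We say that a function or a number has
\emph{size $O(D)$} if it is a polynomial in $\gamma,x,u$, with integer
coefficients, of degree $O(D)$ and length $\exp O(D\log D)$. The length
is the sum of the ordinary absolute values of the coefficients.

\begin{lemma}\label{lem:size}
Let $2\leq M\leq D$ and $F=\sum a_{\mu,\nu}(\theta)F_{\mu,\nu}$, where
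the $a_{\mu,\nu}\in\Z[X]$ have degree less than $D$ and coefficients
bounded by $2^D$. Then $F$ has size $O(D)$. If $|\tau|=O(D)$, so does the
number $(\partial/\partial\xi)^\tau F(0)$.
\end{lemma}

\begin{proof}
Apply one of the operators $\nabla_j$ or $\partial/\partial\xi_i$ to a
polynomial of degree $n$. By the Leibniz rule, the degree increases by
$O(1)$ and the length is multiplied by $O(n+M)$. We start from monomials
of degree at most $M$ and apply $O(D)$ operators. The number of pairs
$(\mu,\nu)$ is polynomial in $D$, which gives both assertions.
\end{proof}

\section{Analytic sections on the tube}\label{sec:tube}

The objects just constructed are defined over a finitely generated
subfield of $\Qpbar$, and hence over a finite extension $K_1/\Qp$. We
take $K_1$ so large that $A$ extends to an abelian scheme $\cA_1$ over
$\cO_{K_1}$ and $B$ is defined over the residue field $k$. Let $\varpi$
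be a square root of a uniformizer of $K_1$. Put $K=K_1(\varpi)$, and let
$\cA$ be the base change of $\cA_1$ to $\cO_K$.

The closure of $\Theta$ extends $L$ to $\cA$. Since $H^1(\cA,\cO)$ is a
lattice in $H^1(A_K,\cO)$, the sheaf $\cE$ extends to $\cA$ as an
extension of $\cO^v$ by $\cO$, after rescaling the quotient. This extends
every $\cF_{M,D}$, and we keep the same notation.

\subsection{Primitives}

The vanishing of $V$ on $B$ enters the analysis through the following
lemma.

\begin{lemma}\label{lem:primitive}
Each coordinate $\lambda_j$ is the Taylor series of an analytic section
of $\cE$ on $\tube B$.
\end{lemma}

\begin{proof}
The class $\alpha_j$ is represented by the cocycle
$(\omega_{j,i},\,u_{j,i'}-u_{j,i})$. By \eqref{eq:rigid}, it vanishes on
$\tube B$. In degree one, the \v{C}ech hypercohomology of an admissible
covering injects into hypercohomology. Hence there are analytic functions
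$h_i$ on $U_i^{\mathrm{an}}\cap\tube B$ with
\[
 dh_i=\omega_{j,i},\qquad h_i-h_{i'}=u_{j,i'}-u_{j,i}.
\]
The functions $u_{j,i}+h_i$ glue to a section of $\cE$ whose differential
is the invariant form attached to $\alpha_j$. After subtracting its value
at the origin, its Taylor series is $\lambda_j$.
\end{proof}

\subsection{A formal model}

These primitives need not be bounded on the open tube, so we pass to a
closed one. Let $\cI$ be the ideal of $B$ in $\cA_1$. On a small affine
neighborhood $\Spec S_1$ of a point of $B$,
\[
 \cI=(\varpi^2,s_1,\ldots,s_c),
\]
where $(s_1,\ldots,s_c)$ is a smooth map to $\mathbf A^c$. Put
$S=S_1\otimes\cO_K$. The ring
\[
 S[\varpi^{-1}\cI]=S[s_1/\varpi,\ldots,s_c/\varpi]
\]
does not depend on the generators, and it is smooth over the polynomial
ring $\cO_K[s_1/\varpi,\ldots,s_c/\varpi]$. The $\varpi$-adic completions
of these rings glue to a quasi-compact formal scheme $\cX$ over $\cA$.
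Its generic fiber is the part of $\tube B$ where
$|s_i|\leq|\varpi|$ for all $i$. By Lemma~\ref{lem:primitive} and
quasi-compactness, there is an integer $b\geq0$ such that
\begin{equation}\label{eq:bounded}
 \varpi^b\lambda_j\in H^0(\cX,\cE)\qquad(1\leq j\leq2c).
\end{equation}

The purpose of the square root is that
\[
 \cJ=\varpi^{-1}\cI\,\cO_\cX=(\varpi,s_1/\varpi,\ldots,s_c/\varpi)
\]
is an ideal of $\cO_\cX$ with quotient $\cO_B$. Thus $\cX$ contains a
copy of the proper variety $B$.

For an integer $a\geq1$, let $\|\cdot\|$ be the Gauss norm on the
polydisc $|\xi_i|,|\lambda_j|\leq|\varpi|^a$. It is the maximum of
$|f_\tau|\,|\varpi|^{a|\tau|}$ over the Taylor coefficients $f_\tau$.

\begin{lemma}\label{lem:model}
For a suitable choice of $a$, the following hold for all $M,D,n\geq1$.
\begin{enumerate}
\item[(i)] The number of classes of $H^0(\cX,\cF_{M,D})$ modulo
$H^0(\cX,\cJ^n\cF_{M,D})$ is at most $\exp O(M^lD^vn^{c+1})$.
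\item[(ii)] Every $F\in H^0(\cX,\cJ^n\cF_{M,D})$ satisfies
$\|F\|\leq|\varpi|^{n-C_1(M+D)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The displayed generators of $\cJ$ form a regular sequence, so
$\cJ^i/\cJ^{i+1}=\Sym^i(\cJ/\cJ^2)$. Division by $\varpi$ identifies
$\cI/\cI^2$ with $\cJ/\cJ^2$. The former is an extension of the conormal
bundle of $B$ in $\cA_k$ by $\cO_B$, and the conormal bundle of an
abelian subvariety is trivial. Hence $\cO_\cX/\cJ^n$ has a filtration
with $\binom{n+c}{c+1}$ graded pieces isomorphic to $\cO_B$. The bundle
$\Sym^D\cE$ has a filtration with $\binom{D+v}{v}$ trivial graded pieces.
It follows that $H^0(\cX,\cF_{M,D}/\cJ^n\cF_{M,D})$ has length at most
\[
 \binom{n+c}{c+1}\binom{D+v}{v}\dim_kH^0(B,L^M).
\]
The last factor is $O(M^l)$ and $k$ is finite. This proves (i).

The zero section of $\cA_1$ reduces into $B$, so
$|s_i(0)|\leq|\varpi|^2$ on a chart containing it. Choose $a$ so large
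that the exponential of $G$ converges on the polydisc and that its image
lies over the part of this chart where all $|s_i|\leq|\varpi|^2$. Since
$0\notin\Theta$, we may also assume that the image avoids
$\pi^{-1}(\Theta)$. Local sections of $\cO_\cX$ then have norm at most
$1$, and the generators of $\cJ$ have norm at most $|\varpi|$. Fixed
local bases of $\cE$ and $L$ consist of functions of finite norm.
Expanding $F$ in these bases gives (ii).
\end{proof}

\subsection{Restriction to the analytic subgroup}

We now count the restrictions to $W$. Each of the $2c$ equations of $W$
lowers the exponent in Lemma~\ref{lem:model}(i) by one.

\begin{proposition}\label{prop:count}
Let $1\leq M\leq D\leq U$ be integers. Let
$\Sigma\subset H^0(\cA,\cF_{M,D})$ be a finite set such that
\[
 \bigl\|(F-F')|_W\bigr\|>|\varpi|^U
\]
for all distinct $F,F'\in\Sigma$. Then
$\log\#\Sigma=O(M^lU^{v-c+1})$.
\end{proposition}

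\begin{proof}
Let $I$ be the set of $\nu\in\N^{2c}$ with $|\nu|\leq U$. To a family
$\mathbf F=(F_\nu)\in\Sigma^I$, attach
\[
 \Phi_{\mathbf F}=\sum_{\nu\in I}F_\nu\,(\varpi^b\lambda)^\nu.
\]
By \eqref{eq:bounded}, this is a section of $\cF_{M,2U}$ on $\cX$.

Let $\mathbf F\neq\mathbf F'$, and choose $\nu$ of least total degree
with $F_\nu\neq F'_\nu$. Regard
$\Phi_{\mathbf F}-\Phi_{\mathbf F'}$ as a series in $\lambda$ whose
coefficients are series in $\xi$. The coefficient of $\lambda^\nu$ is
exactly $\varpi^{b|\nu|}(F_\nu-F'_\nu)|_W$. Therefore
\[
 \|\Phi_{\mathbf F}-\Phi_{\mathbf F'}\|>|\varpi|^{(a+b+1)U}.
\]
Put $n=(a+b+1+3C_1)U$. By Lemma~\ref{lem:model}(ii), the sections
$\Phi_{\mathbf F}$ are pairwise distinct modulo $\cJ^n$. Part (i) of that
lemma gives
\[
 \#I\cdot\log\#\Sigma=O(M^lU^{v+c+1}).
\]
Since $\#I\geq U^{2c}/(2c)!$, the assertion follows.
\end{proof}

\section{The zero estimate}\label{sec:zero}

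We use the following case of Philippon's theorem
\cite[Th\'eor\`eme~2.1]{Philippon}.

\begin{theorem}[Philippon]\label{thm:Philippon}
Let $G$ be a connected commutative algebraic group of dimension $g$ over
$\C$, embedded as a locally closed subvariety of a projective space. Let
$W\subset\Lie G$ be a subspace, $\Gamma\subset G$ a finite subgroup, and
$D,T$ positive integers. Suppose that a form of degree $D$, not
identically zero on $G$, vanishes to order at least $gT+1$ along $W$ at
every point of $\Gamma$. Then there is a connected algebraic subgroup
$G'\neq G$ such that
\[
 T^{\dim W-\dim(W\cap\Lie G')}\cdot\#\bigl(\Gamma/(\Gamma\cap G')\bigr)
 \leq C\,D^{\dim G-\dim G'}.
\]
The constant $C$ depends only on $G$ and the embedding.
\end{theorem}

Our sections have very different degrees on the base and on the fibers.
We balance the two degrees by pulling back under a multiplication map.

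\begin{proposition}\label{prop:zero}
Let $N$ be a sufficiently large integer, and put $M=N^4$ and $D=M^d$. If
$F$ is a nonzero section of $\cF_{M,D}$ over $\Lambda$, then $F|_W$ has a
nonzero Taylor coefficient of order at most $C_2D$.
\end{proposition}

\begin{proof}
Embed $\Lambda$ in $\C$. Suppose that $F|_W$ has order at least
$(d+v)T+1$, where $T\geq D$. We show that $T=O(D)$.

Put $n=N^{2d-2}$, so that $n^2M=D$. Multiplication by $n$ on $G$ is
affine-linear on the fibers, and $[n]^*L\simeq L^{n^2}$. Thus $[n]^*F$
defines a nonzero section of $\Sym^D\cE\otimes L^D$. It vanishes to order
at least $(d+v)T+1$ along $W$ at every point of $\Gamma=G[n]$. Fix
$r\geq1$ such that $\cO(1)\otimes L^r$ is very ample on the
compactification $\mathbf P(\cE)$ of $G$. Multiplying by a nonzero
section of $L^{(r-1)D}$ gives a section of the $D$th power of this
bundle. For large $D$, such a section comes from a form of degree $D$.

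Let $G'$ be the subgroup given by Theorem~\ref{thm:Philippon}. It is an
extension of $A'=\pi(G')$ by a vector group. Define $B'$ as in
Lemma~\ref{lem:restriction}, and write
\[
 d'=\dim A',\qquad l'=\dim B',\qquad \dim G-\dim G'=d-d'+v',
\]
where $0\leq v'\leq v$. The group $\Gamma/(\Gamma\cap G')$ has order
$n^{2(d-d')}=(D/M)^{d-d'}$. With $w=\dim W-\dim(W\cap\Lie G')$, we obtain
\begin{equation}\label{eq:zeroineq}
 T^w\leq CM^{d-d'}D^{v'}\leq CD^{v'+1}.
\end{equation}

The map $G'\to A'$ is a homotopy equivalence. Hence, if an invariant form
on $G$ vanishes on $\Lie G'$, the corresponding class in
\eqref{eq:invariant} restricts to zero on $A'$. Since $G'\neq G$, there
is a nonzero such form, and so $A'\neq A$.

The image of $W$ in $\Lie(G/G')$ has dimension $w$. Its annihilator
consists of the elements of $V\otimes\C$ which vanish on $\Lie G'$. These
lie in the kernel of restriction to $A'$, and by
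Lemma~\ref{lem:restriction} this kernel has dimension $2(d-l)-2(d'-l')$.
Consequently
\[
 w\geq(d-d'+v')-2(d-l)+2(d'-l')=v'+(2l-d)+(d'-2l').
\]
By \eqref{eq:minimal} and the assumption $2l>d$, we have $w\geq v'+1$.
Now \eqref{eq:zeroineq} gives $T=O(D)$.
\end{proof}

\section{Fields of transcendence degree one}\label{sec:degreeone}

\subsection{Gelfond's criterion}

The $p$-adic form of the criterion is due to Adams \cite{Adams}. We
include the proof of the version we need. For a nonzero $f\in\Z[X]$, let
$s(f)$ be the sum of its degree and the logarithm of its Mahler measure.
This quantity is nonnegative and additive under multiplication.

\begin{lemma}\label{lem:Gelfond}
Let $\theta\in\Cp$ with $|\theta|\leq1$. Suppose that, for all large $N$,
there are nonzero polynomials $f_N\in\Z[X]$ with
\[
 s(f_N)\leq\sigma_N,\qquad -\log|f_N(\theta)|\geq3\sigma_N^2,
\]
where $\sigma_N\to\infty$ and $\sigma_N\leq\sigma_{N+1}\leq2\sigma_N$.
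Then $\theta$ is algebraic over $\Q$.
\end{lemma}

\begin{proof}
Assume that $\theta$ is transcendental. By additivity, some irreducible
factor $h_N$ of $f_N$ in $\Z[X]$ satisfies
\begin{equation}\label{eq:factor}
 -\log|h_N(\theta)|\geq3\sigma_Ns(h_N).
\end{equation}
For large $N$ it cannot be a constant. Suppose $h_N\neq\pm h_{N+1}$, and
put $s=s(h_N)$ and $s'=s(h_{N+1})$. The resultant of the two polynomials
is a nonzero integer of ordinary absolute value at most $e^{ss'}$. It
lies in the ideal they generate in $\Z[X]$. Estimating its $p$-adic
absolute value gives
\[
 3\sigma_N\min(s,s')\leq ss'\leq2\sigma_N\min(s,s'),
\]
which is impossible. Thus $h_N$ is eventually independent of $N$, up to
sign. By \eqref{eq:factor} it vanishes at $\theta$, a contradiction.
\end{proof}

\subsection{The auxiliary function}\label{subsec:proofC}

\begin{proof}[Proof of Theorem C]
We continue with the counterexample of Section~\ref{sec:extension}. For a
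large integer $N$, put
\[
 M=N^4,\qquad D=M^d,\qquad U=ND^2.
\]
Let $\mathcal P$ be the set of functions
$\sum a_{\mu,\nu}(\theta)F_{\mu,\nu}$, where each $a_{\mu,\nu}\in\Z[X]$
has degree less than $D$ and coefficients in $[0,2^D)$. By
Lemma~\ref{lem:functions} and the transcendence of $\theta$, different
choices give different functions. Hence
\begin{equation}\label{eq:many}
 \log\#\mathcal P\gg M^dD^{v+2}=N^{4c}M^lD^{v+2}.
\end{equation}

A section of $\cF_{M,D}$ on $A_K$ extends to $\cA$ if it is integral at
the generic point of the special fiber. A local basis of $\cE$ at that
point, containing $1$, defines a Gauss valuation on the function field of
$G_K$. The elements $\gamma_i,x_a,u_j$ and a local generator of $L$ have
fixed valuations. Lemma~\ref{lem:size} therefore gives
\[
 \varpi^{C_3D}\mathcal P\subset H^0(\cA,\cF_{M,D}).
\]
On the other hand, $v\leq2c$ by \eqref{eq:v}, so
\[
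 M^lU^{v-c+1}=M^lN^{v-c+1}D^{2v-2c+2}\leq N^{c+1}M^lD^{v+2}.
\]
Since $c\geq1$, this is negligible compared with \eqref{eq:many}. By
Proposition~\ref{prop:count}, the difference $F\neq0$ of two suitable
elements of $\mathcal P$ satisfies
\[
 \bigl\|F|_W\bigr\|\leq|\varpi|^{U-C_3D}.
\]

Proposition~\ref{prop:zero} gives a multi-index $\tau$ with
$|\tau|\leq C_2D$ and
\[
 \beta=(\partial/\partial\xi)^\tau F(0)\neq0.
\]
This number is an integer multiple of a Taylor coefficient of $F|_W$, so
\begin{equation}\label{eq:small}
 |\beta|\leq|\varpi|^{U-(C_3+aC_2)D}\leq|\varpi|^{U/2}
\end{equation}
for large $N$. By Lemma~\ref{lem:size}, it has size $O(D)$.

The field $\Q(\gamma)$ is a finite extension of $\Q(\theta)$. Fix a basis
of this extension, and a nonzero $h\in\Z[\theta]$ such that
multiplication by each $h\gamma_i$ has a matrix over $\Z[\theta]$. For a
suitable $C_4$, multiplication by $h^{C_4D}\beta$ has a matrix over
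$\Z[\theta]$ whose entries have degree $O(D)$ and length
$\exp O(D\log D)$. Its determinant is $f_N(\theta)$, for a nonzero
polynomial $f_N\in\Z[X]$ with
\[
 s(f_N)\leq\sigma_N:=C_5D\log D.
\]
The determinant is the product of the conjugates of $h^{C_4D}\beta$ over
$\Q(\theta)$. These are integral over $\Z[\theta]$, so they have $p$-adic
absolute value at most one. Thus $|f_N(\theta)|\leq|\beta|$, and
\eqref{eq:small} gives
\[
 \frac{-\log|f_N(\theta)|}{\sigma_N^2}\gg\frac{N}{(\log N)^2}
 \longrightarrow\infty.
\]
Finally $\sigma_{N+1}/\sigma_N\to1$. Lemma~\ref{lem:Gelfond} makes
$\theta$ algebraic, and this contradiction proves the theorem.
\end{proof}

\begin{remark}\label{rem:sharp}
Let $E/\Qbar$ have CM by a field in which $p$ is inert. Its reduction has
an endomorphism $\psi\neq0$ which conjugates the CM action and satisfies
$\psi^2\in\Z$. In an algebraic eigenbasis for the CM action, $\psi^*$ is
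antidiagonal with rational determinant. Its entries thus generate a field
of transcendence degree at most one. The graph of $\psi$ in
$\overline E^{\,2}$ has no liftable part, so equality holds in Theorem C.
\end{remark}

\subsection{Homomorphisms of the reductions}

We keep a field $\Lambda$ as in Theorem C. All abelian varieties in this
subsection are defined over $\Lambda$ and have good reduction. Reductions
of homomorphisms are $\Lambda$-rational. So are composites of
$\Lambda$-rational maps and inverses of $\Lambda$-rational isogenies.

\begin{corollary}\label{cor:multiplicity}
Let $X_1,\ldots,X_r$ be simple and pairwise nonisogenous, and let $Y$ be
arbitrary. Let $n_i$ be the dimension, over the division algebra
$\End^0(X_i)$, of the space of $\Lambda$-rational maps
$\overline X_i\to\overline Y$. Then
\[
 \sum_in_i\dim X_i\leq2\dim Y.
\]
\end{corollary}

\begin{proof}
Choose bases $\varphi_{i,1},\ldots,\varphi_{i,n_i}$ consisting of
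homomorphisms. Together they define $\varphi:\overline A\to\overline Y$,
where $A=\prod X_i^{n_i}$. Let $B$ be the reduced identity component of
$\ker\varphi$. Then $V_B$ is the image of $\varphi^*$, so it is defined
over $\Lambda$.

A nonzero abelian subvariety of $A$ contains the image of a nonzero
homomorphism $X_i\to A$ for some $i$. Such a map is given by
endomorphisms $\beta_1,\ldots,\beta_{n_i}$ of $X_i$, not all zero. Its
reduction, composed with $\varphi$, is
$\sum_j\varphi_{i,j}\overline\beta_j\neq0$. Hence $B$ has no liftable
part. Theorem C gives $\dim A-\dim Y\leq\dim B\leq\frac12\dim A$.
\end{proof}

\begin{proof}[Proof of Theorem D]
Part (ii) is Corollary~\ref{cor:multiplicity} with $r=1$ and $X_1=Y=A$.

For (i), let $\varphi:\overline A\to\overline Y$ be the given isogeny,
where $Y$ has CM by an \'etale algebra $\mathcal K$ of dimension
$2\dim Y$. Suppose that $A$ has a simple factor $X$ without CM. In the
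isogeny category choose $\iota:X\to A$ and $\rho:A\to X$ with
$\rho\iota=1$. The maps
\begin{equation}\label{eq:corner}
 \overline\rho\,\varphi^{-1}\,\overline\kappa\,\varphi\,\overline\iota
 \in\End^0(\overline X),\qquad\kappa\in\mathcal K,
\end{equation}
are $\Lambda$-rational. The primitive idempotents of
$\mathcal K\otimes\Qpbar$ act with rank one on $H^1_{\dR}(Y/\Qpbar)$, and
their sum is the identity. The $\Qpbar$-span of the maps
\eqref{eq:corner} therefore contains an operator of rank one on
$H^1_{\dR}(X/\Qpbar)$.

Let $z$ be the degree of the center of $\End^0(X)$, and let $zm^2$ be the
dimension of this algebra. Each simple module over
$\End^0(X)\otimes\Qpbar$ occurs in $H^1_{\dR}(X/\Qpbar)$ with
multiplicity $2\dim X/(zm)$. This exceeds one because $X$ does not have
CM, so no element of $\End^0(X)\otimes\Qpbar$ has rank one. It follows
that some map \eqref{eq:corner} is not in $\End^0(X)$.

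The $\Lambda$-rational map $\overline\rho\,\varphi^{-1}$ is nonzero on
the reduction of some simple factor $X'$ of $Y$. This factor has CM and
is not isogenous to $X$. Apply Corollary~\ref{cor:multiplicity} to
$X_1=X$ and $X_2=X'$, with target $X$. We have $n_1\geq2$ and $n_2\geq1$,
which contradicts its conclusion.
\end{proof}

The consequence stated after Theorem D follows from (ii). Indeed,
$\dim_\Q\End^0(\overline A)\geq2\dim A$ by Tate's theorem \cite{Tate},
and this dimension is four for a supersingular elliptic curve.

\section{The ordinary locus and the zeros of
\texorpdfstring{$E_2$}{E2}}\label{sec:ordinary}

\subsection{Comparison with the canonical lift}

We return to the notation of \eqref{eq:normalization}. Write $E$ as
$y^2=4x^3-g_2x-g_3$ with $\omega=dx/y$, and put $\eta=x\,dx/y$. The
coefficients $g_2$ and $g_3$ are rational multiples of $Q$ and $R$. The
unit-root line is spanned by
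\[
 e=\eta-\frac P{12}\,\omega;
\]
see \cite[Appendix~2]{Katz1973} and \cite[\S2]{SB}. Define $e_0$ in the
same way for $(E^{\can},\omega_0)$. It spans an eigenline of the CM
action, so it is defined over $\Qbar$.

\begin{proposition}\label{prop:matrix}
Let $\varphi$ be the identification of the reductions of $E$ and
$E^{\can}$. If $E$ is defined over $\Qpbar$, then $t,P,Q,R\in\Qpbar$, and
\[
 \varphi^*e_0=e,\qquad \varphi^*\omega_0=\omega\pm te.
\]
\end{proposition}

\begin{proof}
Multiplying the generator of the Tate module by $u\in\Zp^\times$ replaces
$q$ by $q^{u^2}$ and multiplies both canonical differentials by $u$. Let
$K/\Qp$ be a finite extension over which $E$, $E^{\can}$, $\omega_0$ and
$\varphi$ are defined, with good reduction. Its Galois group acts on the
Tate module of $\overline E$ through a character $\chi$, and hence
\begin{equation}\label{eq:Galois}
 \sigma(q)=q^{\chi(\sigma)^2},\qquad
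 \sigma(\Omega)=\chi(\sigma)\Omega,\qquad
 \sigma(\omega_{\can})=\chi(\sigma)\omega_{\can}.
\end{equation}
Thus $t$ and $\omega$ are invariant. They are defined over $K$, and so
are $P,Q,R$.

By Katz's computation of the Gauss--Manin connection on the deformation
space \cite[\S\S3.7, 4.2--4.3]{KatzST}, the unit-root line has a
horizontal generator $\epsilon$ with
\[
 \langle\omega_{\can},\epsilon\rangle=\pm1,\qquad
 \nabla\omega_{\can}=\epsilon\,d\log q.
\]
The sections $\epsilon$ and $\omega_{\can}-(\log q)\epsilon$ are
therefore horizontal. The map $\varphi^*$ is parallel transport from the
point $q=1$ \cite[\S2]{BO}. The first equation gives
$\epsilon=\pm\Omega^{-1}e$ at $E$ and $\epsilon=\pm\Omega^{-1}e_0$ at
$E^{\can}$, with the same sign. Substitution gives the two formulas.
\end{proof}

\begin{proof}[Proof of Theorem A]
First let $E$ be defined over $\Qpbar$. Let $\Lambda$ be the algebraic
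closure of $\Q(t,P,Q,R)$ in $\Qpbar$. The equation above defines $E$ over
$\Lambda$, and Proposition~\ref{prop:matrix} shows that $\varphi$ is
$\Lambda$-rational. By Theorem D(i), the field $\Lambda$ has
transcendence degree at least two.

Otherwise, $E$ corresponds to a point $s_1\notin\Qpbar$ of the open disc
of deformations of $\overline E$, in a coordinate $s$ defined over a
finite extension of $\Qp$. On this disc $j$ and $t$ are convergent power
series in $s$ over a finite extension of $\Qp$. For $t$, this follows
from \eqref{eq:Galois} applied to the universal deformation. The zeros of
a nonzero series of this kind belong to $\Qpbar$. So a relation
$f(j,t)=0$ at $s_1$, with $f\in\Q[X,Y]$ irreducible, holds on the whole
disc. The function $t$ is not identically zero, whence $f(X,0)\neq0$. But
$t$ vanishes wherever $q$ is a root of unity, and $j$ takes infinitely
many values at these points. This is impossible. Hence $t$ and
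$j=1728Q^3/(Q^3-R^2)$ are algebraically independent.
\end{proof}

\begin{proof}[Proof of Theorem B]
By \cite[Theorems A and D]{SB}, a nonelliptic zero of $E_2$ is defined
over $\Qpbar$ and does not have CM. In both cases of the theorem,
therefore, $\Q(t,P,Q,R)$ is a subfield of $\Qpbar$ of transcendence
degree at least two. Moreover $\log q\neq0$, since otherwise $E$ would be
isogenous to $E^{\can}$.

We claim that $q$ and $\Omega$ are algebraically independent over
$\Qpbar$. Suppose that $\sum_nf_n(\Omega)q^n=0$, with polynomials $f_n$
over a field $K$ as in the proof of Proposition~\ref{prop:matrix}. The
value of $\chi$ at Frobenius is the unit root of $\overline E$, which is
not a root of unity. Thus $\chi$ has open image, and \eqref{eq:Galois}
gives
\[
 \sum_nf_n\bigl((1+x)\Omega\bigr)\,q^n
 \exp\bigl(n(2x+x^2)\log q\bigr)=0
\]
for all sufficiently small $x\in\Zp$. This is then an identity of power
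series. The series $\exp((2x+x^2)\log q)$ is transcendental over
$\Cp(x)$, so all $f_n$ vanish. This proves the claim.

It follows that
\[
 \Q(q,\log q,\Omega,E_2,E_4,E_6)=\Q(q,\Omega,t,P,Q,R)
\]
has transcendence degree at least four. In the first case $E_2=0$. In the
second, $E_6^2=E_4^3(j-1728)/j$ with $j$ algebraic and nonzero. In each
case the omitted generator is algebraic over the other five.
\end{proof}

\subsection{The Legendre family}

Consider $y^2=x(x-1)(x-\lambda)$ with $\lambda=(1-z)/2$. The fiber at
$z=0$ has CM by $\Z[i]$. In this coordinate the Picard--Fuchs equation is
$(1-z^2)Y''-2zY'-Y/4=0$, with normalized solutions
\[
 Y_0(z)={}_2F_1\!\left(\tfrac14,\tfrac14;\tfrac12;z^2\right),\qquad
 Y_1(z)=z\,{}_2F_1\!\left(\tfrac34,\tfrac34;\tfrac32;z^2\right).
\]
For odd $p$, they converge on the disc $|z|<1$.

\begin{corollary}\label{cor:Legendre}
Let $p$ be odd and let $z\in\Qbar$ satisfy $|z|<1$. If the fiber at $z$
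does not have CM, then at least two of the $p$-adic numbers $Y_0(z)$,
$Y_1(z)$, $Y_0'(z)$, $Y_1'(z)$ are algebraically independent.
\end{corollary}

\begin{proof}
The fibers at $0$ and $z$ have the same reduction. The class of $dx/y$
and its Gauss--Manin derivative form an algebraic basis of de Rham
cohomology in each fiber. In these bases, the four numbers are the
entries of the matrix of parallel transport. Apply Theorem D(i) to the
algebraic closure of the field they generate.
\end{proof}

\subsection{The remaining question}

In the notation of Corollary~\ref{cor:multiplicity}, an ordinary curve
without CM has only two independent maps from $\overline E$ to
$\overline E$. This is the borderline case of that corollary, and by
Remark~\ref{rem:sharp} the bound there cannot be lowered in general. In
Theorem A the canonical lift supplies a third map, at the price of the
extra number $\omega/\omega_E$ in \eqref{eq:three}. For this reason our
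results do not specify which two of the three numbers are independent.

\begin{question}
Let $E/\Qbar$ have good ordinary reduction and no CM. Are the three
numbers \eqref{eq:three} algebraically independent? Are $t,Q,R$
algebraically independent at every nonelliptic zero of $E_2$?
\end{question}

A positive answer to the first question would include the algebraic
independence of the two Frobenius eigenlines of $E$, which is derived
from the period conjecture in \cite{Mohajer}. We do not prove this.

\end{document}
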